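# Monochromatic products and polynomial sums in the positive integers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every finite colouring of $\mathbb N$ contains a monochromatic set $\{x,\,y,\,xy,\,x+P_1(y),\dots,x+P_l(y)\}$, for any rational polynomials $P_i$ with zero constant term. We prove this in any number of variables. The result is a common extension of Hindman's finite sums and products conjecture, Deuber's theorem and the polynomial van der Waerden theorem.

## 1. Introduction

Hindman [Hi] conjectured that every finite colouring of $\mathbb N$ contains a monochromatic set $\{x,y,x+y,xy\}$, and more generally all subset sums and subset products of $m$ numbers. The best previous results are as follows.

* Moreira [M] found monochromatic sets $\{x,xy,x+P_1(y),\dots,x+P_l(y)\}$, with no control on the colour of $y$. Richter and Tsinas [RT] proved a density version for one polynomial.
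* Bowen and Sabok [BS] proved the two-variable conjecture over $\mathbb Q$, and Alweiss [A] proved the full conjecture over $\mathbb Q$.
* For **two** colours, Alweiss, Bowen and Sabok [ABS], extending Bowen [Bo], found $\{x,y,xy,x+y,\dots,x+ly\}$ in $\mathbb N$. They note that their argument adapts to monomials $P$, but that they cannot treat $P(y)=y^2+y$.
* A September 2026 preprint of OpenAI [O] proves Hindman's conjecture in $\mathbb N$. Its theorem covers subset sums and subset products.

We prove the polynomial statement for any number of colours and variables.

**Theorem 1.** *Let $m\ge2$. For $1\le k<m$ let $\mathcal P_k\subset\mathbb Q[x_{k+1},\dots,x_m]$ be a finite set of polynomials with zero constant term. For every finite colouring of $\mathbb N$ there are $x_1>\dots>x_m$ such that all the numbers*
$$\prod_{k\in I}x_k\quad(\emptyset\ne I\subseteq[m]),\qquad x_k+P(x_{k+1},\dots,x_m)\quad(k<m,\ P\in\mathcal P_k)$$
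*are positive integers of the same colour. The $x_k$ can be taken divisible by any given positive integer.*

The case $m=2$ is the statement in the abstract. To my knowledge, $\{x,y,xy,x+y,x+2y\}$ had not been obtained for three colours, and $\{x,y,xy,x+y+y^2\}$ was open even for two. Taking subset sums for $P$ gives Hindman's conjecture. General linear $P$ give Deuber's $(m,p,c)$-sets together with all products of their leading terms. Mixed terms such as $x_1+x_2x_3$ are also included.

Higher powers cannot be allowed in the products. Let $v$ be the $3$-adic valuation. Colour an integer by its last nonzero ternary digit, by $v \bmod 2$, and, when $v\geq1$, by $\lfloor\log_2v\rfloor\bmod 3$. If $x,y,x+y,x+3y$ have one colour, then $v(y)>v(x)$. Hence $v(xy^2)/v(y)\in[2,3)$, and $xy^2$ has a different colour.

**Method and credit.** The architecture comes from [O]: products of random integers at separated scales, divisor weights, prime substitutions, and piecewise nilsequence models of the colours. Lemma 3 is a simple form of the progression comparison there. The Ramsey selection in §7 is from [A, O]. No result of [O] is assumed.

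There are two main new steps.

* Proposition 6 is a weighted counting estimate for polynomial patterns in the presence of arbitrary functions of the products. It uses Bergelson's PET induction [Be], with weights as in [TZ1].
* Proposition 9 is a simultaneous recurrence theorem for the models, in the spirit of Furstenberg's compact-extension argument. It replaces the lifting and nilpotent recurrence arguments of [O]. It also lets us choose each scale after the earlier models are known, which is how we handle polynomials with terms of different degrees.

The proof gives no quantitative bounds.

## 2. Preliminaries

We assume that each $\mathcal P_k$ is nonempty and does not contain $0$. For a vector $(z_j)$ write $z_I=\prod_{j\in I}z_j$. Products of vectors are coordinatewise, and functions are real-valued. Constants may depend on $m$, on the $\mathcal P_k$, and on an integer $n$ fixed in §7.

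### Means and seminorms

Let $w$ be large, $W=w!$ and $U=1+W\mathbb Z$. A positive integer is *smooth* if its prime factors are at most $w$. A *step* is a positive multiple of $W$. Put
$$\theta(Q)=\sum_{p\mid Q,\ p>w}1/p .$$

Limits in $w$ and $X$ are taken along a fixed nonprincipal ultrafilter. Let $\mu_X$ be the probability measure on $U\cap[1,X]$ proportional to $1/z$. Functions on $U$ may depend on $X$, provided they are bounded uniformly in $X$. Define $\mathfrak m(f)=\lim_X\int f\,d\mu_X$. Under $\mathfrak m$, the variable is uniform modulo every integer coprime to $W$, and
$$\mathfrak m\big(f(az+b)\big)=\mathfrak m\big(a1_{z\equiv b\ (a)}f(z)\big)\qquad(a\in U\cap\mathbb N,\ b\in W\mathbb Z).\tag{1}$$

By the Gelfand representation, $\mathfrak m$ defines a measure-preserving action of $W\mathbb Z$. Put $\Delta_af(z)=f(z)f(z+a)$. For steps $Q_1,\dots,Q_j$, the *box seminorm* is given by
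$$\|f\|_{Q_1,\dots,Q_j}^{2^j}=\lim_{N\to\infty}\mathbb E_{u\in[N]^j}\,\mathfrak m(\Delta_{Q_1u_1}\cdots\Delta_{Q_ju_j}f).$$
We write $\|f\|_{j;Q}$ when all directions equal $Q$.

We use the standard properties of these seminorms [HK, Ho, C]. The limit may be taken along arbitrary boxes with growing sides, or one variable at a time, and the corresponding cubic averages converge in $L^2$. The seminorms are symmetric in the directions and satisfy the Gowers–Cauchy–Schwarz inequality. They do not decrease when a direction is added or replaced by a multiple.

### Nilsequences

A *type* consists of a filtered nilmanifold $G/\Gamma$, with a Mal'cev basis, and a bound on Lipschitz norms. A nilsequence of this type is $y\mapsto\Phi(g(y)\Gamma)$, where $g$ is a polynomial sequence and $\Phi$ obeys the bound. Nilsequences of degree $0$ are constants. Finitely many types can be merged by taking products. We quote the following facts.

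**(N1) Inverse theorem** ([GTZ2], in the relative form of [DK]). For $j\ge1$ and $\delta>0$ there are $c>0$ and a type of degree at most $j$ with the following property. If $N$ is large, $|f|\le\nu$ on $[N]$, $\|\nu-1\|_{U^{2j+2}[N]}\le c$ and $\|f\|_{U^{j+1}[N]}\ge\delta$, then $|\mathbb E_{[N]}f\psi|\ge c$ for a nilsequence $\psi$ of that type.

Conversely [GTZ1], if $|f|\le1$ and $|\mathbb E_{[N]}f\psi|\ge\delta$ for a nilsequence of degree at most $j$, then $\|f\|_{U^{j+1}[N]}$ is bounded below in terms of $\delta$ and the type.

**(N2) Equidistribution** [GT, Theorems 8.6 and 10.2, for equal side lengths]. Let $g:\mathbb Z^k\to G$ be polynomial.

* If the basis is $1/\delta$-rational and $g\Gamma$ is not $\delta$-equidistributed on $[N]^k$, then some nontrivial horizontal character $\eta$ has $|\eta|,\ \|\eta\circ g\|_{C^\infty[N]^k}\ll\delta^{-O(1)}$.
* Given $A$ and large $R_0$, there are $R\in[R_0,R_0^{O_A(1)}]$ and a factorization $g=g_1g'g_2$. Here $g_1$ is $(R,N)$-smooth, $g'$ is totally $R^{-A}$-equidistributed in an $R$-rational subnilmanifold, and $g_2$ is $R$-rational, with $g_2\Gamma$ of period at most $R^{O(1)}$.

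**(N3) Recurrence.** For each filtered nilmanifold and $\eta>0$ there is $K_0$ such that every polynomial $g$ satisfies $\operatorname{dist}(g(k)\Gamma,g(0)\Gamma)<\eta$ for some $k\in[K_0]$. Indeed, polynomial orbits are recurrent [L], the condition is open in $g$, and $\mathrm{poly}(\mathbb Z,G)/\mathrm{poly}(\mathbb Z,\Gamma)$ is compact.

**(N4) Lowering the degree** [GT, §7]. Let $G/\Gamma$ have degree at most $j$, where $j\geq1$. Let $\Phi$ be Lipschitz on $(G/\Gamma)^2$ and invariant under the diagonal action of $G_j$. Then $y\mapsto\Phi(g(y)\Gamma,g(y+e)\Gamma)$ is a nilsequence of degree at most $j-1$, whose type is independent of $g$ and $e\in\mathbb Z$.

To recall the reason, the pair $(g(y),g(y+e))$ is polynomial for the groups $H_l=\{(a,b)\in G_l^2:a^{-1}b\in G_{l+1}\}$, $l\ge0$. After multiplication by a bounded element on the left and an element of $\Gamma^2$ on the right, it takes values in $H_1$. One then divides by $H_j$, which is the diagonal of $G_j$.

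A function $\Psi$ on $U$ is a *local nilsequence* of a given type and step $Q$ if:

* for each $X$, the set $U$ is partitioned into progressions of difference $Q$, called *pieces*, on each of which $\Psi$ is a nilsequence of that type;
* the set of endpoints of pieces has mean zero.

Thus, for fixed $N$, the window $z+Q[-N,N]$ lies in one piece outside a set of mean zero. Local nilsequences of degree at most $j$ and step $Q$ are closed under Lipschitz combinations and under the substitutions in (1). The step may be replaced by any multiple.

### Weights

A random variable $\sigma$ with finitely many values in $U\cap\mathbb N$ is *admissible* if $\mathbb P(d\mid\sigma)\le\tau(d)^n/d$ for all $d$, where $\tau$ is the divisor function. Its *weight* is the periodic function
$$\nu(z)=\mathbb E_\sigma\,\sigma1_{\sigma\mid z}.$$
By (1), $\mathfrak m(\nu f)=\mathbb E_\sigma\mathfrak m(f(\sigma\,\cdot))$. If $\nu$ is a weight, so is $(1+\nu)/2$. Under $\mu_X$ we have $\mathbb P(d\mid t)\le1/d$, so a product of at most $n$ independent variables with laws $\mu_{X_j}$ is admissible.

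## 3. Four lemmas

**Lemma 2 (correlations).** *Let $\ell_1,\dots,\ell_N$ be random elements of $\prod_{p>w}\mathbb Z_p$, each Haar distributed, whose joint components at different primes are independent. Suppose that $\mathbb P(p\mid\ell_i,\ p\mid\ell_j)\le\kappa_p$ for $i\ne j$, and that $\kappa=\sum_p\kappa_p\le1$. Then for any weights,*
$$\mathbb E\prod_i\nu_i(\ell_i)=1+O_N(\kappa+1/w).$$

*Proof.* Expand the weights using independent $\sigma_i$. Let $d_i$ be the part of $\sigma_i$ supported on primes that divide at least two of $\sigma_1,\dots,\sigma_N$. Conditionally on the $\sigma_i$, the expectation is $d_1\cdots d_N\,\mathbb P(d_i\mid\ell_i\ \forall i)$. A given tuple $d$ arises with probability at most $\prod\tau(d_i)^n/d_i$. So the error is at most
$$\sum_{d\ne(1,\dots,1)}\prod_i\tau(d_i)^n\Big(\mathbb P(d_i\mid\ell_i\ \forall i)+\frac1{d_1\cdots d_N}\Big),$$
summed over tuples in which no prime divides exactly one entry.

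Each of the two sums is an Euler product minus $1$. The local probability is at most $\min(\kappa_p,p^{-e})$, where $e$ is the largest exponent of $p$. Hence each Euler factor is $1+O_N(\kappa_p+p^{-2})$. ∎

**Lemma 3 (dilation).** *Fix a type, $j\ge1$ and $\varepsilon>0$. Suppose $1/w+\theta(Q)$ is sufficiently small. Then for every local nilsequence $\Psi$ of this type and step $Q$, and every admissible $\sigma$,*
$$\mathbb E_\sigma\sup_{b\in W\mathbb Z}\Big(\big|\mathfrak m(\Psi(\sigma\cdot+b))-\mathfrak m(\Psi)\big|+\big|\|\Psi(\sigma\cdot+b)\|_{j;Q}^{2^j}-\|\Psi\|_{j;Q}^{2^j}\big|\Big)\le\varepsilon .$$

*Proof.* We first prove a finite statement.

*Claim.* Given a type, $k$ and $\varepsilon'>0$, there is $J_0$ with the following property. Let $q_1,\dots,q_J$ be pairwise coprime, let $N$ be large in terms of them, and let $\psi$ be a nilsequence of this type on $\mathbb Z^k$. Then for all but $J_0$ indices $i$, the average of $\psi$ over each coset of $q_i\mathbb Z^k$ in $[N]^k$ is within $\varepsilon'$ of its average over $[N]^k$.

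Factorize as in (N2), with $A$ and $R_0$ large. Let $q_0$ be the period of $g_2\Gamma$ and let $D$ be the degree. The exponents $O(1)$ below do not depend on $A$. Up to a proportion $O(1/R)$, partition $[N]^k$ into cubes of progressions with difference $q_0$ and length $NR^{-O(1)}$. On each cube, $\psi$ is within $O(1/R)$ of an $R^{O(1)}$-Lipschitz function of the orbit of $g'$.

Suppose $q=q_i$ is exceptional and coprime to $q_0$. Then $g'$ fails to be $R^{-O(1)}$-equidistributed on the intersection of some cube with some coset of $q\mathbb Z^k$. Otherwise all coset averages would be close to the same sum of integrals.

Apply the first part of (N2) on this intersection, change variables back, and multiply the character by an integer of size $R^{O(1)}$. We obtain a nontrivial horizontal character $\eta$ with $|\eta|\le R^{O(1)}$ such that the real polynomial $\eta\circ g'=\sum\alpha_\beta y^\beta$ satisfies
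$$\alpha_\beta\in q^{-D}\mathbb Z+O(R^{O(1)}N^{-|\beta|})\qquad(\beta\ne0).$$
Suppose two coprime values of $q$ give the same $\eta$. For large $N$ their rational approximations to $\alpha_\beta$ coincide, so they are integers. Then $\eta\circ g'$ is nearly constant modulo $1$ on a cube of side $NR^{-O(1)}$. This contradicts total equidistribution when $A$ is large. So there are at most $R^{O(1)}$ exceptions, proving the claim.

Now take independent copies $\sigma_1,\dots,\sigma_J$ of $\sigma$. With probability $1-O(J^2/w+J\theta(Q))$, they are pairwise coprime and coprime to $Q$. On this event, apply the claim for $\mathfrak m$-almost every $z$ to
$$y\mapsto\Psi(z+Qy),\qquad (y,u)\mapsto\prod_{\omega\in\{0,1\}^j}\Psi\big(z+Q(y+\omega\cdot u)\big).$$
Use the cosets given by $z+Qy\equiv b$ and $u\equiv0\pmod{\sigma_i}$. Average over $z$, let $N\to\infty$, and use (1). The sum over $i$ of the suprema in the lemma is then $O(J\varepsilon'+J_0)$. Take $\varepsilon'$ small and then $J$ large. ∎

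**Lemma 4 (local inverse theorem).** *For $j\ge0$ and $\delta>0$ there are $c>0$ and a type of degree at most $j$ with the following property. Suppose $\|f\|_{j+1;Q}\ge\delta$, and either*

* *$|f|\le1$, or*
* *$j\geq1$, $|f|\le2\nu$ for a weight $\nu$, and $1/w+\theta(Q)\le c$.*

*Then $\mathfrak m(f\Psi)\ge c$ for a local nilsequence $\Psi$ of that type and step $Q$.*

*Conversely, if $|f|\le1$ and $|\mathfrak m(f\Psi)|\ge\delta$ for a local nilsequence of degree at most $j$ and step $Q$, then $\|f\|_{j+1;Q}$ is bounded below in terms of $\delta$ and the type.*

*Proof.* Put $f_z(y)=f(z+Qy)$. For every $r$,
$$\mathfrak m_z\|f_z\|_{U^r[N]}^{2^r}\longrightarrow\|f\|_{r;Q}^{2^r}\qquad(N\to\infty).$$
The converse follows by applying (N1) on windows. For $j=0$, the $U^1$ norm is the absolute value of the mean, and no inverse theorem is needed in either direction.

In the weighted case, apply Lemma 2 to the forms $z+Q\,\omega\cdot u$, with $\kappa_p=1/p$ for $p\mid Q$ and $\kappa_p=p^{-2}$ otherwise. This gives $\|\nu-1\|_{r;Q}^{2^r}\ll_r1/w+\theta(Q)$. Also
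$$\|f_z\|_{U^{j+1}[N]}\ll_j1+\|\nu_z-1\|_{U^{2j+2}[N]}.$$
So in either case, for all large $N$, (N1) applies to $f_z/2$ on a set of $z$ whose mean is bounded below in terms of $j$ and $\delta$. Thus
$$\mathfrak m_z\sup_\psi|\mathbb E_{[N]}f_z\psi|\ge3c,$$
where $\psi$ ranges over one type.

Choose $N=N_X\le\log X$ tending to infinity along the ultrafilter, so slowly that the corresponding $\mu_X$-average is at least $2c$. Partition the classes modulo $Q$ into progressions of length $N_X$ with a random offset, and choose a nearly optimal $\psi$ on each. Some choice of offsets gives the required $\Psi$. ∎

The next lemma is a case of the concatenation phenomenon of Tao and Ziegler [TZ2]. We include a direct proof.

**Lemma 5 (concatenation).** *For $s\ge1$ and $\delta>0$ there are $J$ and $c>0$ with the following property. Let $|f|\le1$, and let $Q_1,\dots,Q_J$ be steps with $\gcd(Q_i,Q_j)=M$ for $i\ne j$. If $\|f\|_{s;Q_i}\ge\delta$ for all $i$, then $\|f\|_{s^2;M}\ge c$.*

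*Proof.* Let $A_{a,b}$ be the average over $i$ of the $2^{a+b}$-th power of the box seminorm of $f$ with $a$ directions $Q_i$ and $b$ directions $M$. It suffices to prove and iterate the inequality
$$A_{a,b}^2\le1/J+A_{a-1,a+b}^{2^{1-2a}}\qquad(a\geq 1).$$
By differencing in the directions $M$ and using Jensen's inequality, we may assume $b=0$.

Work in the measure-preserving system. Let $D_i$ be the dual function, that is, the $L^2$ limit of $\mathbb E_{u\in[N]^a}\prod_{\omega\ne0}f(\cdot+Q_i\,\omega\cdot u)$. Then $A_{a,0}=\int f\,\mathbb E_iD_i$, so
$$A_{a,0}^2\le1/J+\mathbb E_{i\ne j}\Big|\int D_iD_j\Big|.$$
The last integral is a Gowers inner product along $Q_i$, with $D_j$ at one vertex. Cauchy–Schwarz in $a-1$ of its directions gives
$$\Big|\int D_iD_j\Big|^{2^{a-1}}\le\limsup_N\mathbb E_{u\in[N]^{a-1}}\Big|\int F_u\cdot\Delta^uD_j\Big|.$$
Here $\Delta^u=\Delta_{Q_iu_1}\cdots\Delta_{Q_iu_{a-1}}$, and $F_u$ is the projection of $\Delta^uf$ onto the $Q_i$-invariant functions.

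The function $\Delta^uD_j$ is a product of dual functions along $Q_j$. Shift all their averaging variables by one common vector, average over that vector, and apply Gowers–Cauchy–Schwarz. This bounds the integral by $\|F_u\|_{a;Q_j}$. Since $F_u$ is $Q_i$-invariant and is a limit of averages of shifts of $\Delta^uf$,
$$\|F_u\|_{a;Q_j}=\|F_u\|_{a;M}\le\|\Delta^uf\|_{a;M}.$$
Hölder's inequality in $u$ and $i$ finishes the proof. ∎

## 4. The counting estimate

Let $h_1,\dots,h_m$ be smooth, with $W^2h_k\mid h_{k+1}$. For large $w$ and $P\in\mathcal P_k$, the polynomial $P(hz)/h_k$ has coefficients in $W\mathbb Z$.

Let $\sigma_1,\dots,\sigma_m$ be independent and admissible, with weights $\nu_k$. Put $z_k=\sigma_kt_k$ and
$$\mathbf E=\mathbb E_\sigma\,\mathfrak m_{t_m}\cdots\mathfrak m_{t_1}.$$
Take functions $|\varphi_I|\le1$ on $\mathbb Z$ and $|g_{k,P}|\le1+\nu_k$ on $U$. The function $g_{k,P}$ may depend on the parameter $X$ of the $k$-th mean. Define
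$$\Lambda=\mathbf E\prod_{\emptyset\ne I\subseteq[m]}\varphi_I(z_I)\prod_{k<m}\prod_{P\in\mathcal P_k}g_{k,P}\Big(z_k+\frac{P(hz)}{h_k}\Big).\tag{2}$$

**Proposition 6.** *There is $s\ge2$, depending only on the $\mathcal P_k$, and there is a smooth step $M=M(w,h)$ for all large $w$, with the following property. For every $\delta>0$ there is $\delta'>0$ such that, for every $J$ and every $w\ge w_0(\delta,J)$, the inequality $|\Lambda|\ge\delta$ implies the following. For each $(k,P)$ there are steps $Q_1,\dots,Q_J$ with*
$$\gcd(Q_i,Q_j)=M\ \ (i\ne j),\qquad\theta(Q_i)\le w^{-1/2},\qquad\|g_{k,P}\|_{s;Q_i}\ge\delta'.\tag{3}$$

*Proof.* Fix the function $g=g_{k_0,P_0}$ to be estimated. There are finitely many choices, so $s$ and $M$ may depend on this choice; at the end take the largest $s$ and use a common multiple for $M$ in Step 5.

**Step 1: removing the functions $\varphi_I$.** Sample primes $p\equiv1\pmod W$ from $(K,K^C]$ with probability proportional to $1/p$. Let $L=\sum1/p$ over this range. We choose $C$ so that $L$ is very large in terms of $w$ and the weights. Then we take $K$ large in terms of everything else.

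Fix $I$ and a cyclic permutation $\pi$ of $I$. For independent primes $p_1,\dots,p_m$, put $q_j=p_{\pi(j)}$ for $j\in I$, and $q_j=1$ otherwise. Since $\mathfrak m_t(\mathbb E_p\,p1_{p\mid t}-1)^2\le1/L$, identity (1) gives, for bounded $H$ and $|\varphi|\le1$,
$$\mathbf E\,\varphi(z_I)H(z)\approx\mathbb E_p\mathbf E\,\varphi(p_Iz_I)H(pz)=\mathbf E\,\varphi(z_I)\,\mathbb E_p\Big(\prod_jq_j1_{q_j\mid t_j}\Big)H(pz/q).$$
The error is $O(\|H\|_\infty L^{-1/2})$.

Apply Cauchy–Schwarz, introducing an independent copy $p',q'$. Terms with $q_j=q_j'$ for some $j\in I$ contribute $O(\|H\|_\infty^2/L)$. In the other terms substitute $t\mapsto qq't$. We obtain
$$|\mathbf E\,\varphi(z_I)H(z)|^2\le\mathbb E_{p,p'}\mathbf E\,H(pq'z)H(p'qz)+O(\|H\|_\infty^2L^{-1/2}).$$

Apply this once for each $I$, with fresh primes each time. For fixed primes, the copies of any remaining $\varphi_{I'}$ still form a function of $z_{I'}$ bounded by $1$. The result is
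$$\mathbb E_\xi\,\mathfrak m\prod_k\nu_k(z_k)\prod_{k,P,\omega}g_{k,P}\Big(a_k^\omega z_k+\frac{P(ha^\omega z)}{h_k}\Big)\gg\delta^{O(1)}.\tag{4}$$
Here $\xi$ lists the primes, $\omega\in\{0,1\}^{2^m-1}$, and $\mathfrak m$ now denotes $\mathfrak m_{z_m}\cdots\mathfrak m_{z_1}$. From now on we treat the entries of $\xi$ as formal variables. The coordinates of $a^\omega$ are products of prime variables, and each prime variable occurs at most once in $a^\omega$.

For fixed $k$, the polynomials $P(a^\omega x)/a_k^\omega$ are pairwise distinct. Indeed, suppose two agree. Setting all primes equal to $1$ shows that they have the same $P$. Suppose their indices $\omega$ differ at the step for $I$. Set all primes except the $p_j$ of that step equal to $1$. For a monomial $x^\alpha$ of $P$ and $\beta=\alpha-e_k$, we get $p^\beta=q^\beta$. Thus $\beta$ vanishes off $I$ and is constant on $I$. This is impossible, because $\beta$ has both a positive and a negative entry.

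**Step 2: nodes.** A *node in row $k$* is a polynomial
$$\ell=az_k+R(z_{k+1},\dots,z_m),$$
where $a$ is a product of distinct prime variables and $R$ has coefficients in $W\mathbb Z[\xi]$. Each node carries a function bounded by $2\nu'_k$, where $\nu_k'=(1+\nu_k)/2$. Nodes are labelled *active* or *inactive*, and inactive nodes carry $\nu'_k$ itself. Two nodes lie in the same *cluster* if $\ell/a-\ell'/a'$ does not involve $z$.

The factors of (4) give a list of nodes, all declared active. By Step 1 they lie in distinct clusters. Choose a node $\ell_0$ carrying $g$ and call it the *target*. Make the substitution $z_{k_0}\mapsto z_{k_0}+(h_mz_m)^D/h_{k_0}$, where $D$ exceeds all the degrees of the polynomials $P$. This preserves $\mathfrak m$ and makes every node in row $k_0$ nonlinear.

Let $\Pi$ be the product of all prime variables. For a node $\ell_c=a_cz_k+R_c$, define the action *centred at $\ell_c$* by
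$$T_u:\quad z_j\mapsto z_j+W\Pi u_j\ \ (j\ne k),\qquad z_k\mapsto z_k-\frac{R_c(z+W\Pi u)-R_c(z)}{a_c}.$$
This action of $\mathbb Z^{m-1}$ preserves $\mathfrak m$ and maps nodes to nodes. It fixes exactly the nodes in the cluster of $\ell_c$. We also use the translation action $z_{k_0}\mapsto z_{k_0}+W\Pi u$.

An *operation* with one of these actions does the following.

* Nodes fixed by the action become inactive.
* Every other node $\ell$ is kept and is joined by a copy $\ell\circ T_u$, with the same function and label.
* The vector $u$ is added to $\xi$. Its entries are independent differences of two independent uniform elements of $[K]$, or of a longer interval.

The polynomials $\ell/a$ remain distinct, and descendants of different clusters remain in different clusters. For nodes with different parents, this is seen by setting $u=0$.

In the variables $h_jz_j$, $Wh_ju_j$ and the primes, each $h_k\ell$ is a rational polynomial independent of $w$ and $h$. Our sequence of operations will depend only on these polynomials. Since $W$ and the $h_j$ are smooth, all the nonzero polynomials that arise stay nonzero modulo every $p>w$, once $w$ is large.

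It follows that for any of the lists of distinct nodes that arise,
$$\mathbb E_\xi\,\mathfrak m\prod_\ell\nu'_{\mathrm{row}(\ell)}(\ell)=1+O(1/w).\tag{5}$$
To see this, note that the weights are periodic. As $K\to\infty$, the primes equidistribute in $\prod_{p>w}\mathbb Z_p^\times$ and the entries of $u$ equidistribute in $\prod_{p>w}\mathbb Z_p$. In the limit each node is Haar distributed, and two nodes in different rows are independent. If $p$ divides two nodes in one row, then it divides the nonzero polynomial $a'R-aR'$, which has probability $O(1/p)$ by the Schwartz–Zippel bound. The variable $z_k$ must also lie in one residue class. So Lemma 2 applies with $\kappa_p\ll p^{-2}$.

Now write the current integrand as $GH$, where $G$ is the product over the fixed nodes, and let $V$ be the product of their weights. Invariance, Cauchy–Schwarz and (5) give
$$|\mathbb E_\xi\mathfrak m\,GH|^2\ll\mathbb E_\xi\mathfrak m\,V\,|\mathbb E_{u'}H\circ T_{u'}|^2=\mathbb E_{\xi,u}\mathfrak m\,V\,H\,(H\circ T_u),$$
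where $u'$ is uniform in a box. Thus each operation preserves a lower bound $\gg\delta^{O(1)}$.

**Step 3: the sequence of operations.** Relative to a centre $\ell_c$, describe the active clusters in its row by the polynomials $\Xi=\ell/a-\ell_c/a_c$, taken modulo constants in $z$. The centred operation removes $\Xi=0$ and replaces every other $\Xi(z)$ by the pair $\Xi(z),\ \Xi(z+W\Pi u)$.

Define the *profile* to be $(\dots,n_2,n_1)$, where $n_e$ is the number of distinct leading homogeneous parts of degree $e$. After an operation, move the centre to an active cluster of least degree $e$. This leaves $n_{e'}$ unchanged for $e'>e$ and lowers $n_e$ by one. So the profile decreases lexicographically, and the process terminates.

Use this process to make rows $1,\dots,k_0-1$ inactive, in that order. These operations act on row $k_0$ by translations. As the target is nonlinear, it stays alone in its cluster.

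In row $k_0$, start with a centre whose difference from the target has the largest possible degree. The target then has maximal relative degree. While this degree is at least $2$, perform the operation and choose the next centre as follows.

* If some active cluster in the row has a leading part different from the target's, choose such a cluster of least degree.
* Otherwise choose the new copy of the target. The maximal degree then drops by exactly one.

In both cases the profile decreases, the target keeps maximal degree, and it stays alone in its cluster. So we reach a list in which all differences between active clusters of row $k_0$ are linear. From now on, $\xi$ denotes only the parameters introduced up to this point.

Operate once at each remaining active cluster of row $k_0$ other than the target's. These operations create no new active clusters in that row. Finally, operate with the translation of $z_{k_0}$, which makes all rows $k>k_0$ inactive.

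Let $s$ be the number of operations in the last paragraph, and let $u^{(1)},\dots,u^{(s)}$ be their parameters. Only the target cluster is now active. It contributes $G(\ell_0)$, where
$$G=\Delta_{L_1(u^{(1)})}\cdots\Delta_{L_s(u^{(s)})}g .$$
Here $\ell_0=az_{k_0}+R$, and the $L_i$ are nonzero linear forms with coefficients in $aW\mathbb Z[\xi]$.

**Step 4: a box seminorm.** Let $V$ be the product of the inactive weights, and $V_0$ the product of the weights of the target cluster. The action centred at $\ell_0$ fixes $G(\ell_0)$ and moves every inactive node. Expanding the square and using (5),
$$|\mathbb E\,\mathfrak m\,G(\ell_0)(V-1)|^2\ll\mathbb E\,\mathfrak m\,V_0\,(\mathbb E_{u'}V\circ T_{u'}-1)^2\ll1/w .$$

Let $Y(\xi)$ be the limit of $\mathbb E_{u^{(1)},\dots,u^{(s)}}\mathfrak m\,G(\ell_0)$ as the ranges of the $u^{(i)}$ tend to infinity one at a time. We have shown that $\mathbb E_\xi Y\gg\delta^{O(1)}$ for large $w$. Also $\mathbb E_\xi Y^2\ll1$. This follows from the proof of (5), applied to two copies of the target cluster with the same $\xi$ and independent $z,u^{(i)}$. Hence there is $\delta_1=\delta_1(\delta)>0$ with
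$$\mathbb P_\xi(Y\ge\delta_1)\ge\delta_1.\tag{6}$$

Choose a formally nonzero coefficient of each $L_i$, and let $Q(\xi)$ be the absolute value of their product. Suppose the sampled primes are distinct and $Q(\xi)\ne0$. By (1),
$$\mathfrak m\,G(\ell_0)=\mathfrak m(\lambda G),\qquad\lambda(b)=a\,\mathfrak m(1_{R\equiv b\ (a)}).$$
Modulo each prime factor of $a$, the polynomial $R$ equals $P_0(ha^\omega z)/h_{k_0}$. This is nonconstant, since that prime occurs in no other coordinate of $a^\omega$. As $a$ has $O(1)$ prime factors, Schwartz–Zippel gives $\lambda\ll1$.

All the shifts $L_i(u^{(i)})$ preserve residues modulo $a$. By the mean ergodic theorem,
$$Y(\xi)=\sum_{b\bmod a}\lambda(b)\,\|1_{z\equiv b\ (a)}\,g\|_{c_1,\dots,c_s}^{2^s},$$
where $c_i$ is the greatest common divisor of the coefficients of $L_i$. Every term is nonnegative and $c_i\mid Q(\xi)$. Therefore
$$Y(\xi)\ll\|g\|_{c_1,\dots,c_s}^{2^s}\le\|g\|_{s;Q(\xi)}^{2^s}.\tag{7}$$

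**Step 5: choosing the steps.** For $p\le w$, the $p$-adic law of $\xi$ tends, as $K\to\infty$, to Haar measure on a fixed compact open set. The zero set of a nonzero polynomial is null for this measure. So there is a smooth step $M=M(w,h)$ such that, for large $K$, with probability at least $1-1/w$ the number $Q(\xi)$ is nonzero and its smooth part divides $M$.

For $w<p\le\log^2K$, the Siegel–Walfisz theorem and Schwartz–Zippel give $\mathbb P(p\mid Q(\xi))\ll1/p$. A nonzero $Q(\xi)$ has $O_C(\log K)$ prime factors, so larger primes contribute $o(1)$ to $\theta(Q(\xi))$. By Markov's inequality, $\theta(Q(\xi))\le w^{-1/2}$ with probability $1-O(w^{-1/2})$. The sampled primes are distinct with probability tending to $1$.

Suppose $Q_1,\dots,Q_{i-1}$ have been chosen, and take $K$ large in terms of them. The probability that $Q(\xi)$ shares a prime $p>w$ with one of them is $O(Jw^{-1/2})$. For $w\ge w_0(\delta,J)$, (6) therefore gives a $\xi$ that avoids all these exceptional events and has $Y(\xi)\ge\delta_1$. Let $Q_i$ be $M$ times the part of $Q(\xi)$ coprime to $W$. It is a multiple of $Q(\xi)$, so (7) gives (3). ∎

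## 5. Models of the colours

Fix $s$ as in Proposition 6 and put $S=s^2$. Let $t_1,\dots,t_n$ be independent with laws $\mu_{X_1},\dots,\mu_{X_n}$, and write
$$\operatorname{Lim}=\lim_w\lim_{X_n}\cdots\lim_{X_1}.$$
This is a limit along an ultrafilter on the parameters, and "most parameters" refers to that ultrafilter. Note that $t_1$ is the largest variable.

Let $\Omega$ be the corresponding Loeb probability space. A uniformly bounded family of functions of $t$ defines an element of $L^\infty(\Omega)$, whose integral is the Lim of the integrals. Conversely, every bounded measurable function is represented by such a family, with the same bounds.

A *scale* is a sequence $h=h(w)$ of smooth numbers. Finitely many values of $w$ are always ignored, and scales called $M$ are divisible by $W$.

A *block* is a set $B\subseteq[n]$ with $|B|\ge2$. Its *pivot* is $i=\min B$ and its *tail* is $T=B\setminus\{i\}$. Let $\nu_B$ be the weight of $t_T$. Let $Z_B$ be the Loeb space of $(U,\mu_{X_i})$ formed with the parameters $w$ and $X_j$, $j\in B$. Once $w$ and the tail parameters are fixed, a family on $Z_B$ is a function in the sense of §2, with $X=X_i$.

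Let $\mathcal N_B(j,M)$ consist of the families that are local nilsequences of step $M(w)$, with a type of degree at most $j$ that does not depend on the parameters. Let $\mathcal Z_B(j,M)$ be the $\sigma$-algebra they generate. They form an algebra and a lattice, so they are dense in its $L^1$ space. Put $\mathcal N_B=\bigcup_M\mathcal N_B(S,M)$, and let $\mathcal Z_B$ be the $\sigma$-algebra it generates.

Any countably many scales $M_l$ have the common multiple $\prod_{l\le w}M_l(w)$. Hence
$$\text{every }\mathcal Z_B\text{-measurable function is }\mathcal Z_B(S,M)\text{-measurable for some }M.\tag{8}$$

On $\Omega$, consider families that depend only on $w$ and on $X_l,t_l$ for $l\ge i$. Let $\mathcal F(i,j,M)$ be generated by those that, as functions of $t_i$, are local nilsequences of step $M$ and of a fixed type of degree at most $j$. Their dependence on $t_{i+1},\dots,t_n$ is arbitrary. Therefore
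$$\cdots\subseteq\mathcal F(i+1,S,M)\subseteq\mathcal F(i,0,M)\subseteq\mathcal F(i,1,M)\subseteq\cdots\subseteq\mathcal F(i,S,M)\subseteq\cdots.\tag{9}$$

A *shift for $B$* is a $W\mathbb Z$-valued function $v$ of $w,t_{i+1},\dots,t_n$.

**Lemma 7.** *For each shift $v$, the map $\Psi\mapsto\Psi(t_B+v)$ on $\mathcal N_B$ extends to a measure-preserving embedding $\iota_v:L^\infty(\mathcal Z_B)\to L^\infty(\Omega)$. For $F\in L^\infty(\mathcal Z_B(S,M))$ and $0\le j\le S$,*
$$\mathbb E\big(\iota_vF\mid\mathcal F(i,j,M)\big)=\iota_v\,\mathbb E\big(F\mid\mathcal Z_B(j,M)\big).\tag{10}$$

*Proof.* The map respects products and lattice operations. It preserves integrals by Lemma 3 with $\sigma=t_T$. So it extends as claimed.

It sends $\mathcal Z_B(j,M)$-measurable functions to $\mathcal F(i,j,M)$-measurable ones. So it remains to treat the case where $|F|\le1$ and $F$ is orthogonal to $\mathcal N_B(j,M)$. Then $\operatorname{Lim}\|F\|_{j+1;M}=0$ by Lemma 4.

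Take $\Psi\in\mathcal N_B(S,M)$ with $|\Psi|\le1$ and $\|\Psi-F\|_1\le\varepsilon$. By Lemma 3,
$$\operatorname{Lim}\mathbb E_{t_{i+1},\dots,t_n}\|\Psi(t_T\cdot+v)\|_{j+1;M}^{2^{j+1}}=\operatorname{Lim}\|\Psi\|_{j+1;M}^{2^{j+1}}\le\varepsilon .$$
By the converse part of Lemma 4, the correlation of $\iota_v\Psi$ with any fixed generator of $\mathcal F(i,j,M)$ tends to $0$ with $\varepsilon$. The generators form an algebra, so (10) follows. ∎

**Lemma 8.** *Let $f$ be a $\{0,1\}$-valued function on $U$ depending only on $w$. There is a $\mathcal Z_B$-measurable $F$ with $0\le F\le1$, called the model of $f$, with these properties.*

*(a) $\iota_0F>0$ almost everywhere on $\{f(t_B)=1\}$.*

*(b) For each $\delta'>0$ there are $J$ and $\varepsilon>0$, depending only on $\delta'$ and $s$, such that the following holds. Let $\Psi\in\mathcal N_B$ satisfy $0\le\Psi\le1$ and $\|\Psi-F\|_1\le\varepsilon$, and let $M$ be any scale. Then for most parameters there are no steps $Q_1,\dots,Q_J$ satisfying (3) for the function $\nu_Bf-\Psi$.*

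*Proof.* Define $\mathcal N^+$ like $\mathcal N_B$, but allow any step $Q$ that depends on $w$ and the tail parameters and has $\operatorname{Lim}\theta(Q)=0$. This is again an algebra and a lattice. For $\Psi\in\mathcal N^+$, Lemma 3 gives
$$|\operatorname{Lim}\mathfrak m(\nu_Bf\Psi)|\le\operatorname{Lim}\mathfrak m(\nu_B|\Psi|)=\int_{Z_B}|\Psi|.$$
The functional on the left is positive. So there is $F^+$ on $Z_B$ with $0\le F^+\le1$ and
$$\operatorname{Lim}\mathfrak m\big((\nu_Bf-F^+)\Psi\big)=0\qquad(\Psi\in\mathcal N^+).\tag{11}$$
Put $F=\mathbb E(F^+\mid\mathcal Z_B)$.

For $\Psi\in\mathcal N_B$, (11) says that $\int_\Omega f(t_B)\,\iota_0\Psi=\int F\Psi$. By density this also holds for $\Psi=1_{\{F=0\}}$, which proves (a).

For (b), take $J$ and $c$ from Lemma 5 with $\delta'/2$. Suppose the steps $Q_i$ exist for most parameters. We can choose them as functions of $w$ and the tail parameters. By (11) and the weighted case of Lemma 4,
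$$\operatorname{Lim}\|\nu_Bf-F^+\|_{s;Q_i}=0.$$
So $\|F^+-\Psi\|_{s;Q_i}\ge\delta'/2$ for all $i$ and most parameters. Lemma 5 gives $\operatorname{Lim}\|F^+-\Psi\|_{S;M}\ge c$.

On the other hand, $F^+-F$ is orthogonal to $\mathcal N_B$. Hence $\operatorname{Lim}\|F^+-F\|_{S;M}=0$ by Lemma 4. Thus $c\le\varepsilon^{1/2^S}$, which is false for small $\varepsilon$. ∎

## 6. Simultaneous recurrence

Fix a scale $M$. A *test* consists of a block $B$, a set $A\in\mathcal Z_B(S,M)$, and a polynomial
$$v(d)=v_0+v_1d+\dots+v_Dd^D,$$
where the $v_l$ are shifts for $B$ and $M\mid v_l$ for $l\ge1$. It defines events $C(d)=\{\iota_{v(d)}1_A=1\}\subseteq\Omega$.

The shifts for different blocks need not come from commuting transformations of $\Omega$. Identity (10) takes the place of commutativity in the next proof.

**Proposition 9.** *Take finitely many tests, with events $C_\alpha(d)$. Let $E\subseteq\bigcap_\alpha C_\alpha(0)$ have positive measure. Then $E\cap\bigcap_\alpha C_\alpha(d)$ has positive measure for some $d\in\mathbb N$.*

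*Proof.* A test has *level* $(i,j)$ if its pivot is $i$ and $j$ is least with $A\in\mathcal Z_B(j,M)$. Its events then lie in $\mathcal F(i,j,M)$. Order the finitely many levels as in (9). We induct on the highest level $(i,j)$ present, proving the statement for all finite families at once. The empty family is trivial. Call the tests of level $(i,j)$ *top tests*, and let $q$ be their number.

We use one observation throughout. For $\Psi\in\mathcal N_B(j,M)$ and fixed $d$, the points $t_B+v(0)$ and $t_B+v(d)$ almost surely lie in the same piece. This is because their difference is a multiple of $M$ that stays fixed as $X_i\to\infty$.

If $j=0$, it follows that $C_\alpha(d)=C_\alpha(0)$ almost everywhere for each top test. These tests can then be dropped.

Now let $j\ge1$ and $\mathcal G=\mathcal F(i,j-1,M)$. Choose $\beta>0$ such that $E_0=\{\mathbb P(E\mid\mathcal G)>\beta\}$ has measure greater than $\beta$. Put $\varepsilon=\beta/(4q)$.

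*Approximation errors give tests of lower level.* For each top test choose $\Psi_\alpha\in\mathcal N_{B_\alpha}(j,M)$ with $\|1_{A_\alpha}-\Psi_\alpha\|_1\le\varepsilon^2$. The set
$$A_\alpha'=\Big\{\mathbb E\big(|1_{A_\alpha}-\Psi_\alpha|\ \big|\ \mathcal Z_{B_\alpha}(j-1,M)\big)\le\varepsilon\Big\}$$
has measure at least $1-\varepsilon$. Let $C'_\alpha(d)$ be the events of the test $(B_\alpha,A'_\alpha,v_\alpha)$, which has lower level. By (10),
$$\mathbb E\big(|1_{C_\alpha(d)}-\iota_{v_\alpha(d)}\Psi_\alpha|\ \big|\ \mathcal G\big)\le\varepsilon\quad\text{on }C'_\alpha(d).\tag{12}$$

*Returns of the nilsequences are $\mathcal G$-measurable.* Give the nilmanifold of $\Psi_\alpha$ a smooth metric invariant under its central torus $G_j/(G_j\cap\Gamma)$. Suppose $t_{B_\alpha}+v_\alpha(0)$ is the $y$-th point of its piece, and let $g$ be the polynomial sequence of that piece. Put
$$\rho_\alpha(d)=\operatorname{dist}\Big(g(y)\Gamma,\ g\Big(y+\frac{v_\alpha(d)-v_\alpha(0)}M\Big)\Gamma\Big).$$
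By (N4), as a function of $t_i$ this is a local nilsequence of step $M$ and of a fixed type of degree at most $j-1$. So the event
$$R(d)=\{\rho_\alpha(d)\le\eta\text{ for all top tests }\alpha\}$$
lies in $\mathcal G$. Fix $\eta>0$ so small, in terms of the Lipschitz bounds, that for every $d$,
$$|\iota_{v_\alpha(d)}\Psi_\alpha-\iota_{v_\alpha(0)}\Psi_\alpha|\le\varepsilon\quad\text{almost everywhere on }R(d).\tag{13}$$

The maps $k\mapsto g\big(y+(v_\alpha(kd)-v_\alpha(0))/M\big)$ are polynomial for fixed longer filtrations. Applying (N3) on the product of the nilmanifolds gives $K_0$ such that
$$R(d)\cup R(2d)\cup\dots\cup R(K_0d)=\Omega\qquad\text{for every }d.\tag{14}$$

*The induction.* The set $E'=E_0\cap\bigcap_\alpha C'_\alpha(0)$ lies in $\mathcal G$ and has measure at least $\beta-q\varepsilon>0$. For each original test that is not a top test, $C_\alpha(0)$ lies in $\mathcal G$ and contains $E$. It therefore contains $E'$, up to a null set.

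Apply the induction hypothesis to $E'$, using these lower tests and the primed tests, each with all the polynomials $d\mapsto v_\alpha(kd)$, $k\le K_0$. Then use (14). We obtain $d^*\in\mathbb N$ and a set $E''\subseteq E'\cap R(d^*)$ in $\mathcal G$, of positive measure, on which all lower and primed events hold at $d^*$.

By (12) at $0$ and at $d^*$, and by (13), every top test satisfies
$$\mathbb P\big(C_\alpha(0)\setminus C_\alpha(d^*)\mid\mathcal G\big)\le3\varepsilon\quad\text{on }E''.$$
Hence, with the intersection taken over all the original tests,
$$\mathbb P\Big(E\cap\bigcap_\alpha C_\alpha(d^*)\ \Big|\ \mathcal G\Big)\ge\beta-3q\varepsilon>0\quad\text{on }E''.\qquad∎$$

## 7. Proof of Theorem 1

Let $\chi$ be an $r$-colouring of $\mathbb N$. A *frame* is a list of blocks $B_k=\{i_k\}\cup T_k$, $k\in[m]$, with
$$i_1<\dots<i_m<T_1<\dots<T_m,$$
where inequalities between sets hold elementwise.

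**Choice of $n$.** Choose $n$ so that every $r$-colouring of the nonempty subsets of $[n]$ has a frame whose nonempty unions all have one colour. Such an $n$ exists for the following reason. By Folkman's theorem there is $L$ such that every $r$-colouring of $[L]$ has $b_1,\dots,b_m\ge2$ whose subset sums lie in $[L]$ and have one colour. By Ramsey's theorem, for large $n$ there is an $L$-element subset of $[n]$ within which the colour of a set depends only on its size. Inside it, take a frame with $|B_k|=b_k$.

A *requirement* is a pair $(B,R)$, where $B=B_k$ and $R(x)=P(x_{B_{k+1}},\dots,x_{B_m})$ for some frame and some $P\in\mathcal P_k$. There are finitely many requirements. The polynomial $R$ involves only variables of index greater than $\min B$, and each of its monomials contains a variable of index greater than $\max B$.

**Choice of scales.** We construct scales $h_j$ with $W^2h_1\cdots h_{j-1}\mid h_j$, colours $\gamma_B$, and sets $\Omega=E_0\supseteq E_1\supseteq\dots\supseteq E_n$ of positive measure. For a block $B$, let $F_B$ be the model of
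$$f_B(z)=1[z>0,\ \chi(h_Bz)=\gamma_B].$$
For a requirement with $B\subseteq[j]$, define the shift
$$v^{(j)}=R(h_1t_1,\dots,h_jt_j,0,\dots,0)/h_B.$$
We arrange that the following hold on $E_j$.

1. $\chi(h_Bt_B)=\gamma_B$ for every nonempty $B\subseteq[j]$.
2. $\iota_{v^{(j)}}F_B>0$ for every requirement $(B,R)$ with $B\subseteq[j]$.

Suppose stage $j-1$ is complete. By (8), choose $M$ such that every $F_B$ with $B\subseteq[j-1]$ is $\mathcal Z_B(S,M)$-measurable. Put
$$h_j=d\,MW\,h_1\cdots h_{j-1},$$
with $d\in\mathbb N$ to be chosen.

For a requirement with $B\subseteq[j-1]$, the shift $v^{(j)}$ is a polynomial in $d$. Its constant term is $v^{(j-1)}$. Its other coefficients are divisible by $M$, because $W$ clears the denominators of $P$. So the triples $(B,\{F_B>0\},v^{(j)})$ are tests whose events at $d=0$ contain $E_{j-1}$. Proposition 9 gives $d$, and a subset of $E_{j-1}$ of positive measure on which property 2 holds for these requirements.

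Pass to a further subset of positive measure on which the colours $\chi(h_Bt_B)$ with $\max B=j$ are constant. This defines the new $\gamma_B$. A requirement with $\max B=j$ has $v^{(j)}=0$, so property 2 holds for it almost everywhere by Lemma 8(a). This completes stage $j$.

**A positive count for the models.** Apply the choice of $n$ to the colouring $B\mapsto\gamma_B$. We get a frame whose nonempty unions all have one colour $\gamma$. Put
$$x_k=h_{B_k}t_{B_k},\qquad v_{k,P}=P(x_{k+1},\dots,x_m)/h_{B_k}.$$
By properties 1 and 2 on $E_n$,
$$\Theta=\int_\Omega\ \prod_{\emptyset\neq I\subseteq[m]}1[\chi(x_I)=\gamma]\ \prod_{k,P}\iota_{v_{k,P}}F_{B_k}>0 .$$

Let $N_0=\sum_k|\mathcal P_k|$ and $\delta=\Theta/(4N_0)$. Take $\delta'$ from Proposition 6, and then $J$ and $\varepsilon\le\delta$ from Lemma 8(b). Choose $\Psi_k\in\mathcal N_{B_k}$ with $0\le\Psi_k\le1$ and $\|\Psi_k-F_{B_k}\|_1\le\varepsilon$.

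All pivots of the frame precede all its tails, so their limits are taken first. For fixed $w$ and tail parameters we are therefore in the setting of (2). The data are $\sigma_k=t_{T_k}$, the numbers $h_{B_k}$ in place of $h_k$, and the indicators of the colour $\gamma$, suitably dilated, as the $\varphi_I$. Note that $W^2h_{B_k}\mid h_{B_{k+1}}$. With $g_{k,P}=\Psi_k$, Lemma 7 gives
$$\operatorname{Lim}\Lambda\ge\Theta-N_0\varepsilon\ge3\Theta/4 .$$

**Passing to the colours.** Suppose the configuration in Theorem 1 does not exist. The inequalities $x_1>\dots>x_m$ hold outside a set of mean zero, and every $x_k$ is divisible by $w!$. So with $g_{k,P}=\nu_{B_k}f_{B_k}$ we have $\Lambda=0$ for all large $w$.

Replace the $N_0$ factors one at a time. For some fixed $(k,P)$ and most parameters, we obtain an average of the form (2) with $|\Lambda|\ge\delta$ and
$$g_{k,P}=\nu_{B_k}f_{B_k}-\Psi_k .$$
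Proposition 6 gives steps $Q_1,\dots,Q_J$ satisfying (3) for this function. The number $M$ there depends only on $w$ and the $h_{B_l}(w)$, so it is a scale. This contradicts Lemma 8(b) and proves Theorem 1. ∎

## References

[A] R. Alweiss, *Monochromatic sums and products over $\mathbb Q$*, arXiv:2307.08901.

[ABS] R. Alweiss, M. Bowen, M. Sabok, *Sums, products, and exponents in two-colorings of the naturals*, arXiv:2512.09598.

[Be] V. Bergelson, *Weakly mixing PET*, Ergodic Theory Dynam. Systems 7 (1987).

[Bo] M. Bowen, *Monochromatic products and sums in 2-colorings of $\mathbb N$*, Adv. Math. 462 (2025).

[BS] M. Bowen, M. Sabok, *Monochromatic products and sums in the rationals*, Forum Math. Pi 12 (2024).

[C] Q. Chu, *Convergence of multiple ergodic averages along cubes for several commuting transformations*, Studia Math. 196 (2010).

[DK] P. Dodos, V. Kanellopoulos, *Uniformity norms, their weaker versions, and applications*, Acta Arith. 203 (2022).

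[GT] B. Green, T. Tao, *The quantitative behaviour of polynomial orbits on nilmanifolds*, Ann. of Math. 175 (2012); erratum, 179 (2014).

[GTZ1] B. Green, T. Tao, T. Ziegler, *An inverse theorem for the Gowers $U^4$-norm*, Glasgow Math. J. 53 (2011).

[GTZ2] B. Green, T. Tao, T. Ziegler, *An inverse theorem for the Gowers $U^{s+1}[N]$-norm*, Ann. of Math. 176 (2012), and erratum.

[Hi] N. Hindman, *Partitions and sums and products of integers*, Trans. Amer. Math. Soc. 247 (1979).

[HK] B. Host, B. Kra, *Nonconventional ergodic averages and nilmanifolds*, Ann. of Math. 161 (2005).

[Ho] B. Host, *Ergodic seminorms for commuting transformations and applications*, Studia Math. 195 (2009).

[L] A. Leibman, *Pointwise convergence of ergodic averages for polynomial sequences of translations on a nilmanifold*, Ergodic Theory Dynam. Systems 25 (2005).

[M] J. Moreira, *Monochromatic sums and products in $\mathbb N$*, Ann. of Math. 185 (2017).

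[O] OpenAI, *Monochromatic finite sums and products in the positive integers*, preprint, 23 September 2026, github.com/openai/math.

[RT] F. K. Richter, K. Tsinas, *Density regularity of $\{x,x+y,xy\}$ in the integers*, arXiv:2609.30410.

[TZ1] T. Tao, T. Ziegler, *The primes contain arbitrarily long polynomial progressions*, Acta Math. 201 (2008).

[TZ2] T. Tao, T. Ziegler, *Concatenation theorems for anti-Gowers-uniform functions and Host–Kra characteristic factors*, Discrete Anal. 2016:13.
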